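\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\dd}{\,dx}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Uniqueness for the quasilinear Lane--Emden problem]{Uniqueness of positive solutions of the quasilinear Lane--Emden problem in planar convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Omega\subset\R^2$ be a bounded convex open set and let $1<p<q<p^*$. We prove that the equation $-\Delta_pu=u^{q-1}$ has exactly one positive solution in $W^{1,p}_0(\Omega)$. Nothing is assumed about the energy or the Morse index of the solution, or about the regularity of $\partial\Omega$. This settles in the plane the quasilinear version of the uniqueness conjecture of Gidas--Ni--Nirenberg and Dancer, recently proved for $p=2$. We also show that $u^{-(q-p)/p}$ is strictly convex, and that the Poincar\'e--Sobolev constant satisfies a Brunn--Minkowski inequality. The proof combines a variational Minkowski problem with an index count on a surface built from the stress tensor of the solution.
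\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded open set and let $1<p<q<p^*$, where $p^*=2p/(2-p)$ if $p<2$ and $p^*=\infty$ otherwise. The sharp constant in the Poincar\'e--Sobolev inequality is
\begin{equation}\label{eq:lambda}
\lambda_{p,q}(\Omega)=\min_{\varphi\in W^{1,p}_0(\Omega)\setminus\{0\}}
\frac{\int_\Omega|\nabla\varphi|^p\dd}{\left(\int_\Omega|\varphi|^q\dd\right)^{p/q}}.
\end{equation}
If $\Omega$ is connected, a multiple of each minimizer is a weak solution of the Lane--Emden problem
\begin{equation}\label{eq:LE}
-\Delta_pu=u^{q-1},\qquad u>0\ \text{ in }\Omega,\qquad u\in W^{1,p}_0(\Omega),
\end{equation}
where $\Delta_pu=\diver(|\nabla u|^{p-2}\nabla u)$. The solutions obtained in this way are the \emph{ground states}. We set
\[
\alpha=\frac p{q-p},\qquad \beta=\alpha q>2,\qquad \theta=\frac{p(\beta-2)}\beta=p-2+\frac{2p}q .
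\]
The equation is invariant under the rescalings
\begin{equation}\label{eq:scaling}
u\longmapsto\rho^\alpha u(\rho\,\cdot+c),\qquad\rho>0,\ c\in\R^2,
\end{equation}
and $\lambda_{p,q}(t\Omega)=t^{-\theta}\lambda_{p,q}(\Omega)$. We ask how many solutions \eqref{eq:LE} can have when $\Omega$ is convex, and we prove the following.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded convex open set and let $1<p<q<p^*$. Then problem \eqref{eq:LE} has exactly one solution $u$. This solution has a single critical point, and $u^{-(q-p)/p}$ is strictly convex, with positive definite Hessian away from that point.
\end{theorem}

In particular, the minimizer in \eqref{eq:lambda} is unique up to a factor. The same proof gives a second result.

\begin{theorem}\label{thm:BM}
Let $\Omega_0,\Omega_1\subset\R^2$ be bounded convex open sets and let $1<p<q<p^*$. Then
\[
\lambda_{p,q}(\Omega_0+\Omega_1)^{-1/\theta}\ge\lambda_{p,q}(\Omega_0)^{-1/\theta}+\lambda_{p,q}(\Omega_1)^{-1/\theta},
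\]
with equality if and only if $\Omega_0$ and $\Omega_1$ are homothetic.
\end{theorem}

Throughout, two sets are homothetic if they differ by a translation and a dilation with positive ratio. We first describe what was known.

\subsection*{The case of the Laplacian}
For $p=2$, uniqueness in a ball follows from the symmetry theorem of Gidas, Ni and Nirenberg \cite{GNN79}. It can fail in annuli and dumbbells, and the conjecture that it holds in convex sets goes back to \cite{GNN79} and to Dancer \cite{Da88}. In planar convex sets, Lin \cite{Lin94} proved that the ground state is unique and has strictly convex level curves. De Marchis, Grossi, Ianni and Pacella \cite{DGIP19} obtained uniqueness among all solutions for large $q$. The planar conjecture has just been proved by Chen, Luo, Peng, Zhong and Zhou \cite{CLPZZ26} for smooth convex sets, and by Bartolucci, Cosentino, Dutta and Thizy \cite{BCDT26} for all convex sets. Thus Theorem~\ref{thm:main} is known for $p=2$.

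\subsection*{The case of the $p$-Laplacian}
For $q<p$ the positive solution is unique in every bounded domain, by a theorem of D\'\i az and Sa\'a \cite{DiSa87}. For $q>p$ there is uniqueness in balls, by radial symmetry \cite{DS04} and an ODE argument \cite{AY94}, while thin annuli carry several ground states \cite{Ka00}. Brasco and Lindgren \cite{BL23} proved that the ground state of a smooth domain is unique when $p>2$ and $q$ is close to $p$. They left open the extension to all positive solutions, even in that range. For $p$ larger than the dimension and $q=\infty$, the extremals of convex sets are unique by \cite{HL19}. The main obstacle for $p\ne2$ is that the linearized equation degenerates on the critical set of $u$, whose structure is not known in advance.

\subsection*{Concavity and Brunn--Minkowski inequalities}
The first eigenfunction of a convex set is log-concave, by Brascamp and Lieb \cite{BrLi76} for $p=2$ and by Sakaguchi \cite{Sak87} for every $p$. Brunn--Minkowski inequalities for the first eigenvalue and for the torsional rigidity can be found in \cite{BrLi76,Co05,CCS06}. These results concern exponents $q\le p$. Theorems~\ref{thm:main} and~\ref{thm:BM} give their planar counterparts for $q>p$.

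\subsection*{Idea of the proof}
We follow the strategy introduced for $p=2$ in \cite{CLPZZ26,BCDT26}: a solution $u$ is compared with a ground state $v$ of another convex set $L$, chosen so that the two have the same boundary flux on the circle of normal directions. We claim no novelty for the case $p=2$ of any step.

We encode the flux in a planar convex body $Z_u$. Integrating the stress tensor of $u$ gives an immersed surface in the upper half-space, with boundary $\partial Z_u$. Related constructions for the Laplacian appear in \cite{Ke79,Tra14}. The set $L$ is found by the variational approach to Minkowski problems, as in \cite{Je96}. Since no analogue of Lin's theorem is available, we deduce the power concavity of $v$ from the optimality of $L$. Here we use nodal domains of derivatives of $v$, in the manner of \cite{Lin94,CC98}. The surface of $v$ is then convex, and its dilates foliate the half-space. An index count in the spirit of H.~Hopf shows that the surface of $u$ is a leaf. Degenerate contacts are removed by a generic translation, which is possible because the critical set of $u$ is negligible and that of $v$ is a point.

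\subsection*{Plan of the paper}
Section~\ref{sec:prelim} deals with the boundary behavior and the critical set of a solution, and Section~\ref{sec:surface} constructs its surface. The comparison solution is obtained in Section~\ref{sec:mink}. Section~\ref{sec:rigid} contains the index count, and Section~\ref{sec:proofs} the proofs of the two theorems. We close with some questions in Section~\ref{sec:further}.

\section{The solution and its critical set}\label{sec:prelim}
In this section and the next, $u$ is any solution of \eqref{eq:LE} in a bounded convex open set $\Omega\subset\R^2$. We denote by $d$ the distance from $\partial\Omega$, put $p'=p/(p-1)$, and write
\[
\sigma=|\nabla u|^{p-2}\nabla u,\qquad \PP=\frac1{p'}|\nabla u|^p+\frac1qu^q,\qquad K=\{x\in\Omega:\nabla u(x)=0\}.
\]
Since $q<p^*$, the function $u$ is bounded. Its gradient is locally H\"older continuous \cite{Tol84}, up to the relative interior of any flat part of $\partial\Omega$ (by odd reflection), and $u$ is analytic in $\Omega\setminus K$. Moreover $\sigma\in W^{1,2}_{\rm loc}(\Omega)$, since $\diver\sigma$ is bounded \cite{CM18}. Comparison with one-dimensional barriers in supporting strips gives $u\le Cd$. The interior gradient estimate then shows that $u$, extended by zero, is Lipschitz in $\R^2$.

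\begin{lemma}\label{lem:boundary}
There is $c>0$ such that $|\nabla u|\ge cu/d$ near $\partial\Omega$. If $x_k\to\bar x\in\partial\Omega$, every limit point of $-\nabla u(x_k)/|\nabla u(x_k)|$ is an outer normal of $\Omega$ at $\bar x$.
\end{lemma}
\begin{proof}
Let $\mathcal T$ be the interior of the tangent cone at $\bar x$, and put $u_k=u(x_k+d(x_k)\,\cdot)/u(x_k)$. It suffices to show that a subsequence of $\nabla u_k(0)$ tends to a nonzero vector whose scalar product with each $e\in\mathcal T$ is nonnegative.

Along a subsequence, the domains of the $u_k$ converge to a set $G$ which is a Lipschitz epigraph in each direction $e\in\mathcal T$. We have $-\Delta_pu_k=V_ku_k^{p-1}$ with $V_k\to0$ uniformly. The Harnack inequality and the boundary H\"older estimate \cite{Tru67} hold uniformly in $k$, and they imply the Carleson estimate by the argument of \cite{CFMS81}. So the $u_k$ are bounded and equicontinuous on bounded sets. A further subsequence converges in $C^1_{\rm loc}(G)$ to a positive $p$-harmonic function $U$, which vanishes continuously on $\partial G$.

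We now use the boundary Harnack principle of Lewis and Nystr\"om \cite{LN10}. If $U_1,U_2$ are two such functions and $y_0\in\partial G$, it states that
\[
\left|\log\frac{U_1(y)}{U_2(y)}-\log\frac{U_1(y')}{U_2(y')}\right|\le C\left(\frac{|y-y'|}R\right)^a,\qquad y,y'\in G\cap B_R(y_0),
\]
where $C,a>0$ depend only on $p$ and on the Lipschitz constant. Letting $R\to\infty$, we see that $U$ is determined by $U(0)=1$.

Given $e\in\mathcal T$, write $G=\{y_2>g(y_1)\}$ with the $y_2$-axis along $e$. The $p$-harmonic function in $\{|y_1|<R,\ 0<y_2-g(y_1)<R\}$ with boundary values $y_2-g(y_1)$ is nondecreasing in $y_2$, by comparison with its translates. After normalization at $0$, these functions converge to $U$ as $R\to\infty$, by the compactness and uniqueness just proved. Hence $e\cdot\nabla U\ge0$ for all $e\in\mathcal T$. Finally, the gradient of a planar $p$-harmonic function is either constant or an open map \cite{Ma88}. In both cases $\nabla U(0)\ne0$.
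\end{proof}

The bilinear form of the linearized equation is
\[
Q(\phi,\psi)=\int_{\Omega\setminus K}\big(A\nabla\phi\cdot\nabla\psi-(q-1)u^{q-2}\phi\psi\big)\dd,
\]
where $A=|\nabla u|^{p-2}I+(p-2)|\nabla u|^{p-4}\nabla u\otimes\nabla u$. We write $Q(\psi)=Q(\psi,\psi)$. Given a vector field $Y(x)=e+sx$, with $e\in\R^2$ and $s\in\R$, let $g_t$ be its flow and set
\begin{equation}\label{eq:jacobi}
u_t=\exp(\alpha st)\,u\circ g_t,\qquad j=\partial_tu_t|_{t=0}=Y\cdot\nabla u+\alpha su .
\end{equation}
Each $u_t$ is a rescaling of the form \eqref{eq:scaling}. The next facts are essentially contained in \cite{DS04}.

\begin{lemma}\label{lem:critical}
The following properties hold.
\begin{enumerate}
\item $K$ is compact, $|K|=0$, and $\Omega\setminus K$ is connected.
\item $|\nabla u|^{p-2}|D^2u|^2$ is integrable on $\Omega'\setminus K$ for each $\Omega'\Subset\Omega$.
\item $Q(j,\psi)=0$ for every Lipschitz $\psi$ with compact support in $\Omega$.
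\end{enumerate}
\end{lemma}
\begin{proof}
(1) Compactness follows from Lemma~\ref{lem:boundary}. We have $D\sigma=0$ a.e.\ on $K$, while $\diver\sigma=-u^{q-1}<0$. Hence $|K|=0$. One component of $\Omega\setminus K$ contains a collar of $\partial\Omega$. Any other component $G$ would satisfy $\partial G\subset K$, so that $\sigma\in W^{1,2}_0(G)$ and $\int_G\diver\sigma\dd=0$, which is impossible.

(2) Subtract the equations for $u(\cdot+te)$ and $u$, and test with $\chi\,(u(\cdot+te)-u)$, where $0\le\chi\in C_c^\infty(\Omega)$. Since $u$ is Lipschitz and $\sigma\in W^{1,2}_{\rm loc}$,
\[
\int_\Omega\chi\,\big(\sigma(\cdot+te)-\sigma\big)\cdot\big(\nabla u(\cdot+te)-\nabla u\big)\dd\le Ct^2 .
\]
The integrand is nonnegative, and Fatou's lemma gives the claim.

(3) Differentiate the weak equation for $u_t$ at $t=0$. This is allowed because $\sigma\in W^{1,2}_{\rm loc}$, and outside $K$ the derivative of $|\nabla u_t|^{p-2}\nabla u_t$ is $A\nabla j$.
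\end{proof}

\section{The surface associated with a solution}\label{sec:surface}
The stress tensor
\[
T=\sigma\otimes\nabla u-\Big(\frac1p|\nabla u|^p-\frac1qu^q\Big)I
\]
is a $C^1$ function of $(u,\sigma)$, so it belongs to $W^{1,2}_{\rm loc}(\Omega)$. Its divergence vanishes outside the null set $K$, and hence in $\Omega$. Therefore $T$ is the cofactor matrix of $D\zeta$, for a map $\zeta\in C^1(\Omega;\R^2)$ which is unique up to an additive constant:
\begin{equation}\label{eq:zeta}
D\zeta=\PP I-\sigma\otimes\nabla u .
\end{equation}
The map $\zeta$ has a Lipschitz extension to $\overline\Omega$. We define $Z_u=\conv\zeta(\partial\Omega)$.

\begin{lemma}\label{lem:Z}
The set $Z_u$ has nonempty interior, and $\zeta(\partial\Omega)=\partial Z_u$. For each $\bar x\in\partial\Omega$, the outer normals of $\Omega$ at $\bar x$ are the outer normals of $Z_u$ at $\zeta(\bar x)$.
\end{lemma}
\begin{proof}
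Assume $0\in\Omega$. Parametrize $\partial\Omega$ counterclockwise by arclength as $x(\ell)$, with tangent $\tau$. For $r<1$,
\[
\frac d{d\ell}\zeta(rx(\ell))=r\big(\PP\tau-(\tau\cdot\nabla u)\sigma\big),
\]
where $\PP,\nabla u,\sigma$ are evaluated at $rx(\ell)$. For a.e.\ $\ell$ there is an interior tangent disc at $x(\ell)$. For such $\ell$, Hopf's lemma gives $u\ge c(\ell)d$ at $rx(\ell)$. Then Lemma~\ref{lem:boundary} yields $\liminf\PP>0$ and $\tau\cdot\nabla u\to0$ as $r\uparrow1$. Passing to a weak limit, we find $\frac d{d\ell}\zeta(x(\ell))=g\tau$ with $g>0$ a.e.

Thus, for each unit vector $n$, the functions $n\cdot x$ and $n\cdot\zeta$ increase, decrease and stay constant on the same arcs of $\partial\Omega$. So $n\cdot\zeta$ is not constant, and it is maximal exactly on the face of $\overline\Omega$ with normal $n$. The image of this face is connected, and is therefore the whole corresponding face of $Z_u$.
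\end{proof}

Put $\kappa=q+1-q/p$ and define
\[
w=u^{-1/\alpha},\qquad \xi=\alpha\nabla w=-u^{-q/p}\nabla u,\qquad \omega=\frac{u^\kappa}\kappa,\qquad X=(\zeta,\omega):\overline\Omega\to\R^3 .
\]
We add the subscript $u$ when several solutions are present. For $\xi\in\R^2$, let
\[
F(\xi)=\frac{|\xi|^p}p-\frac1q,\qquad k(\xi)=\frac{|\xi|^p}{p'}+\frac1q,\qquad N(\xi)=(\xi,-F(\xi)).
\]
Note that $k=\xi\cdot\nabla F-F>0$. The quotient $F(\xi)/|\xi|$ increases from $-\infty$ to $+\infty$ with $|\xi|$, so $N/|N|$ is a bijection from $\R^2$ onto $\mathbb S^2\setminus\{-e_3\}$. By \eqref{eq:zeta},
\begin{equation}\label{eq:dX}
d\omega=-u^q\,\xi\cdot dx,\qquad d\zeta-\nabla F(\xi)\,d\omega=u^qk(\xi)\,dx .
\end{equation}
Hence $X$ is a $C^1$ immersion of $\Omega$ into $\{\omega>0\}$, and $N(\xi)$ is normal to it. The rescaling \eqref{eq:scaling} dilates this surface by $\rho^{\beta-1}$, and a change of the constant in $\zeta$ translates it horizontally. Outside $K$, the equation for $u$ reads
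\begin{equation}\label{eq:xi}
\tr\big(D^2F(\xi)D\xi\big)=q\,k(\xi)\,u^{q/p-1}.
\end{equation}

Let $B(\eta,\xi)=F(\eta)-F(\xi)-\nabla F(\xi)\cdot(\eta-\xi)\ge0$. For fixed $\eta\in\R^2$, \eqref{eq:dX} gives
\begin{equation}\label{eq:height}
\nabla\big(N(\eta)\cdot X\big)=u^q\big[k(\xi)(\eta-\xi)+B(\eta,\xi)\,\xi\big].
\end{equation}
Since $F$ is convex and $F(0)<0$, we also have
\begin{equation}\label{eq:B}
B(t\xi,\xi)-(1-t)k(\xi)=F(t\xi)-tF(\xi)<0,\qquad0<t<1 .
\end{equation}

We say that an analytic function has a \emph{saddle of order} $m\ge2$ at a point if its first nonconstant Taylor term there is, after a linear change of variables, a harmonic polynomial of degree $m$. Such a point is not a local extremum, and it is an isolated zero of the gradient, of index $1-m$.

\begin{lemma}\label{lem:contact}
Let $x_0\in\Omega\setminus K$ and $\xi_0=\xi(x_0)$.
\begin{enumerate}
\item The function $N(\xi_0)\cdot X$ does not have a local minimum at $x_0$.
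\item In the coordinates $(y,\omega)$ of $\R^3$, with $y=\zeta-\omega\nabla F(\xi_0)$, the image of a neighborhood of $x_0$ is an analytic graph $\omega=f(y)$. Suppose that the surface of another solution passes through $X(x_0)$ with the same value of $\xi$, and let $\omega=\tilde f(y)$ be its graph. Then $f-\tilde f$ either vanishes near $y(x_0)$ or has a saddle there.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:height} the Hessian at $x_0$ is $-u^qk(\xi_0)D\xi$. By \eqref{eq:xi} the symmetric matrix $D\xi$ has a positive eigenvalue.

(2) By \eqref{eq:dX}, $Dy$ is an analytic function of $(u,\xi)$, equal to $u^qk(\xi_0)I$ at $x_0$. So $y$ is a local coordinate. The relation $N(\xi)\cdot dX=0$ gives
\[
\nabla f=-\frac\xi{\xi\cdot\nabla F(\xi_0)-F(\xi)},
\]
and the differential of the right-hand side at $\xi_0$ is $-I/k(\xi_0)$. Thus $u$, $\xi$ and $Dy$ are analytic functions of $(f,\nabla f)$. Then \eqref{eq:xi} becomes a quasilinear equation for $f$ with analytic coefficients. Its principal matrix at the given point is $-u^qk(\xi_0)^2D^2F(\xi_0)$, so it is elliptic. The function $\tilde f$ solves the same equation. Hence $f-\tilde f$ solves a homogeneous linear elliptic equation with analytic coefficients, and it vanishes at $y(x_0)$ together with its gradient. The lowest-order Taylor terms give the conclusion.
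\end{proof}

\section{A Minkowski problem}\label{sec:mink}
Fix a compact convex set $Z\subset\R^2$ with nonempty interior. For a bounded convex open set $G$, let
\[
P_Z(G)=\int_{\partial G}h_Z(\nu)\,d\ell=\int_{\mathbb S^1}h_G\,dS_Z .
\]
Here $h$ denotes the support function, $\nu$ the outer normal, and $S_Z$ the length measure of $Z$. This quantity is twice the mixed area of $G$ and $Z$ \cite{Sch14}. It is additive under Minkowski sums and comparable with the perimeter of $G$. We call $L$ \emph{optimal for $Z$} if it minimizes
\[
G\longmapsto\lambda_{p,q}(G)\,P_Z(G)^\theta
\]
among bounded convex open sets. This functional is invariant under homotheties.

\begin{proposition}\label{prop:mink}
Optimal sets for $Z$ exist. If $L$ is one of them and $v$ is any ground state of $L$, then $Z_v$ is homothetic to $Z$.
\end{proposition}
\begin{proof}
A minimizing sequence with $P_Z=1$ has bounded diameters. Its widths are bounded below, because the Poincar\'e and Gagliardo--Nirenberg inequalities give $\lambda_{p,q}(G)\ge c\,\mathrm{width}(G)^{-\theta}$. By monotonicity and scaling, $\lambda_{p,q}$ is continuous under Hausdorff convergence of convex bodies. Blaschke's theorem therefore provides a minimizer.

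Let $Y:\R^2\to\R^2$ be Lipschitz, let $\Phi_t=\mathrm{id}+tY$, and on $\partial L$ put $f=\frac d{d\ell}(Y_2,-Y_1)$. Every bounded $f$ with zero mean arises in this way. For small $t>0$, the set $G_t=\conv\Phi_t(L)$ satisfies
\[
P_Z(G_t)\le\int_{\partial L}h_Z(\nu+tf)\,d\ell .
\]
Indeed, finitely many extreme points of $\overline{G_t}$ occur in the same cyclic order on $\partial G_t$ and on the Jordan curve $\Phi_t(\partial L)$. Since $h_Z$ is sublinear, the polygon they span satisfies the bound, and we pass to the limit.

Let $m_0=\int_Lv^q\dd=\int_L|\nabla v|^p\dd$. At $t=0$, the logarithmic derivative of the quotient \eqref{eq:lambda} of $v\circ\Phi_t^{-1}$ is
\[
-\frac p{m_0}\int_LT_v:DY\dd=-\frac p{m_0}\int_{\partial L}\zeta_v\cdot f\,d\ell,
\]
by Stokes' theorem. With $a=\theta m_0/(pP_Z(L))$, optimality gives
\[
\int_{\partial L}\zeta_v\cdot f\,d\ell\le a\int_{\partial L}h_Z'(\nu;f)\,d\ell,
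\]
where $h_Z'(\nu;\cdot)$ is the one-sided directional derivative. The right-hand side is a continuous sublinear functional on $L^1(\partial L;\R^2)$. By the Hahn--Banach theorem, after adding a constant to $\zeta_v$ the inequality holds for every $f\in L^1$, whatever its mean. Hence $\zeta_v/a$ belongs a.e.\ to the subdifferential of $h_Z$ at $\nu$, which is a face of $Z$. By continuity and Lemma~\ref{lem:Z}, $\partial Z_v\subset\partial(aZ)$. Both sets are Jordan curves, so $Z_v=aZ$.
\end{proof}

\begin{proposition}\label{prop:convex}
Let $L$ be optimal for $Z$ and let $v$ be a ground state of $L$. Then $w=v^{-1/\alpha}$ is convex, and $D^2w$ is positive definite in $L\setminus K_v$.
\end{proposition}
\begin{proof}
In this proof $K$, $A$ and $Q$ refer to $v$. It is enough to show that $\det D^2w\ne0$ in $L\setminus K$. Indeed, $D^2w\ge0$ at a minimum point of $w-x_1$, and $L\setminus K$ is connected, so then $D^2w>0$ in $L\setminus K$. Along any line, the derivative of $w$ is continuous, and it is locally increasing wherever it is nonzero. Hence it is nondecreasing.

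Suppose that $D^2w(x_0)e=0$ for some $x_0\in L\setminus K$ and $e\ne0$. Choose the sign of $e$ so that $s=e\cdot\nabla w(x_0)/w(x_0)\ge0$. Let $Y=e+s(x-x_0)$, and define $v_t$ and $j$ by \eqref{eq:jacobi}. We have
\[
j=-\alpha v^{q/p}(Y\cdot\nabla w-sw),\qquad\nabla(Y\cdot\nabla w-sw)=D^2w\,Y,
\]
so $j(x_0)=0$ and $\nabla j(x_0)=0$.

Call $\psi$ \emph{admissible} if it is Lipschitz with compact support in $L$ and, near $K$, it satisfies $|\nabla\psi|\le C|\nabla v|$ when $s>0$, and $\psi=0$ when $s=0$. We reach a contradiction in four steps.

\medskip\noindent\textbf{Step 1: a second variation inequality.}
Let $j^-=\max\{-j,0\}$. We claim that there are $\phi\in\{j^-,-j^-\}$ and $b\in\R$ such that
\begin{equation}\label{eq:second}
2Q(\phi,\psi)+Q(\psi)\ge0\quad\text{for all admissible $\psi$ with } q\int_Lv^{q-1}\psi\dd=-b .
\end{equation}
Set $m_0=\int v^q\dd$ and
\[
J(z)=\int\Big(\frac{|\nabla z|^p}p-\frac{|z|^q}q\Big)\dd,\qquad\mu(G)=m_0\Big(\frac{P_Z(G)}{P_Z(L)}\Big)^{2-\beta},
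\]
and let $\mathcal D(G,z)=J(z)-\mu(G)/\beta$. Optimality means that $\lambda_{p,q}(G)\ge\mu(G)^{1-p/q}$ for all $G$. Let $z\in W^{1,p}_0(G)$, $m=\int|z|^q\dd$ and $\mu=\mu(G)$. Since $1/\beta=1/p-1/q$, for $m$ and $\mu$ close to $m_0$ we get
\begin{equation}\label{eq:deficit}
\mathcal D(G,z)\ge\frac1p\,\mu^{1-p/q}m^{p/q}-\frac mq-\frac\mu\beta\ge-C(m-\mu)^2 .
\end{equation}

The rescaling \eqref{eq:scaling} multiplies $\mathcal D$ by $\rho^{\beta-2}$. So $\mathcal D(L,v)=\mathcal D(L_t,v_t)=0$, where $L_t$ is the domain of $v_t$. The support function of $\conv(L\cup L_t)$ is $\max\{h_L,h_{L_t}\}$, and that of $L\cap L_t$ is at most $\min\{h_L,h_{L_t}\}$. As $r\mapsto r^{2-\beta}$ is convex and decreasing,
\[
\mu(L\cap L_t)+\mu(\conv(L\cup L_t))\ge\mu(L)+\mu(L_t).
\]
Also $J(\min\{v,v_t\})+J(\max\{v,v_t\})=J(v)+J(v_t)$. Therefore
\[
\mathcal D\big(L\cap L_t,\min\{v,v_t\}\big)+\mathcal D\big(\conv(L\cup L_t),\max\{v,v_t\}\big)\le0 .
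\]
Rescale the second pair. We find that, along a sequence $t\downarrow0$, one fixed choice among
\[
(G_t,z_t)=\big(L\cap L_t,\min\{v,v_t\}\big),\qquad(G_t,z_t)=\big(\conv(L\cup L_{-t}),\max\{v,v_{-t}\}\big)
\]
satisfies $\mathcal D(G_t,z_t)\le0$.

Write $z_t=v+t\phi_t$. The $\phi_t$ are uniformly bounded, and their gradients are bounded on compact subsets of $L\setminus K$. They converge a.e.\ in $L$, together with their gradients, to $\phi=-j^-$ or $\phi=j^-$ respectively. If $s>0$, then $j>0$ on $K$, so $\phi_t=0$ in a fixed neighborhood of $K$. Since $P_Z(G_t)=P_Z(L)+O(t)$, we may assume that $t^{-1}\big(\int z_t^q\dd-\mu(G_t)\big)$ has a limit $b$.

Let $\psi$ be as in \eqref{eq:second}. On its support, $v$ is bounded away from zero and $|\nabla\phi_t|+|\nabla\psi|\le C|\nabla v|$. Taylor's formula, the equation for $v$ and dominated convergence give
\[
J(z_t+t\psi)-J(z_t)=\frac{t^2}2\big(2Q(\phi,\psi)+Q(\psi)\big)+o(t^2).
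\]
Moreover $\int|z_t+t\psi|^q\dd-\mu(G_t)=o(t)$. Applying \eqref{eq:deficit} to $(G_t,z_t+t\psi)$ and using $\mathcal D(G_t,z_t)\le0$, we obtain \eqref{eq:second}.

\medskip\noindent\textbf{Step 2: the nodal domains of $j$.}
Let $\Gamma_\pm$ be the set of $\bar x\in\partial L$ such that $\pm Y(\bar x)$ lies in the interior of the tangent cone at $\bar x$, and let $\Gamma_0$ be the rest of $\partial L$. The field $Y$ is constant or radial. By convexity, $\Gamma_+$ and $\Gamma_-$ are connected, $\Gamma_-\ne\emptyset$, and $\Gamma_0$ is the union of at most two segments, possibly reduced to points, to which $Y$ is tangent.

By Lemma~\ref{lem:boundary}, $\pm j>0$ near each point of $\Gamma_\pm$. Thus a one-sided neighborhood of $\Gamma_\pm$ lies in a single nodal domain $D_\pm$, that is, in a single component of $\{j\neq0\}$. We put $D_+=\emptyset$ if $\Gamma_+=\emptyset$. Every other nodal domain $D$ satisfies $\overline D\cap\partial L\subset\Gamma_0$.

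The function $j$ is analytic and not identically zero in the connected set $L\setminus K$, where it solves the linearized equation. Hence it has a saddle at $x_0$. Take four consecutive nodal sectors at $x_0$. If the first and third lie in the same nodal domain, the Jordan curve theorem shows that the second and fourth do not. So two sectors of the same sign lie in different nodal domains $D$ and $D'$, and we may assume $D\ne D_\pm$.

Pick a point near $x_0$, and different from it, on the boundary of the sector contained in $D'$. There $j=0$ and $\nabla j\neq0$, and a small disc around this point is disjoint from $D\cup K$. If $\psi_0\ge0$ is a smooth bump centered in this disc, integration by parts gives
\[
Q(j^-,\psi_0)=-\int_{\{j=0\}}\psi_0\,\frac{A\nabla j\cdot\nabla j}{|\nabla j|}\,d\ell\ne0 .
\]
After multiplying $\psi_0$ by a small constant of suitable sign, we have
\begin{equation}\label{eq:gain}
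2Q(\phi,\psi_0)+Q(\psi_0)<0 .
\end{equation}

\medskip\noindent\textbf{Step 3: test functions in $D$.}
We construct admissible functions $\psi_n$, $n\ge1$, supported in $D$ and such that
\begin{equation}\label{eq:null}
Q(\psi_n)\to0,\qquad\int_Lv^{q-1}\psi_n\dd\to\int_Dv^{q-1}|j|\dd>0 .
\end{equation}
Let $E$ be the finite set of endpoints of the segments in $\Gamma_0$. Take a logarithmic cutoff $0\le\chi\le1$ which vanishes near $E$, equals one outside a small neighborhood of $E$, and has small Dirichlet integral. Near each point of $\Gamma_0\setminus E$, the function $v$ is $C^1$ up to the flat boundary and $v\ge cd$. Since $Y$ is tangent, $j$ tends to zero on $\Gamma_0\setminus E$. Hence, for $\varepsilon>0$,
\[
\psi=\chi\,(|j|-\varepsilon)^+\mathbf 1_D
\]
has compact support in $D$. Testing the equation for $j$ with $\chi\psi$ gives
\[
Q(\psi)=\int_D\big((|j|-\varepsilon)^+\big)^2A\nabla\chi\cdot\nabla\chi\dd+\varepsilon(q-1)\int_Dv^{q-2}\chi\psi\dd .
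\]
Near $\partial L$ we have $|j|\le C|\nabla v|$, so the first term is at most $C\int|\nabla\chi|^2\dd$. For fixed $\chi$ the second term tends to zero with $\varepsilon$, because $v^{q-2}$ is integrable on $D\cap\supp\chi$.

If $D\cap K=\emptyset$, then $\psi$ is admissible and \eqref{eq:null} follows. Otherwise $s>0$, and for small $\varepsilon$ we have $\psi=Y\cdot\nabla v+\alpha sv-\varepsilon$ near the compact set $D\cap K$. There we replace $Y\cdot\nabla v$ by $\vartheta(|\nabla v|/\delta)\,Y\cdot\nabla v$, where $\vartheta$ is smooth, zero on $[0,1]$ and one on $[2,\infty)$. The resulting function $\psi^\delta$ is admissible and tends uniformly to $\psi$ as $\delta\to0$. By Lemma~\ref{lem:critical}(2),
\[
\int_{L\setminus K}|\nabla v|^{p-2}|\nabla(\psi^\delta-\psi)|^2\dd\le C\int_{\{0<|\nabla v|<2\delta\}\cap\supp\psi}\big(|\nabla v|^{p-2}|D^2v|^2+|\nabla v|^p\big)\dd\to0 .
\]
This justifies the use of the test function $\chi\psi$ and shows that $Q(\psi^\delta)\to Q(\psi)$. So \eqref{eq:null} holds in this case too.

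\medskip\noindent\textbf{Step 4: conclusion.}
By \eqref{eq:null}, there is a bounded sequence $c_n$ such that $\psi_0+c_n\psi_n$ satisfies the constraint in \eqref{eq:second}. The functions $\psi_0$ and $\psi_n$ have disjoint supports. Moreover $Q(\phi,\psi_n)=0$ by Lemma~\ref{lem:critical}(3), because $\phi$ is a multiple of $j$ in $D$. Hence
\[
2Q(\phi,\psi_0)+Q(\psi_0)+c_n^2Q(\psi_n)\ge0 .
\]
Letting $n\to\infty$ contradicts \eqref{eq:gain}.
\end{proof}

\begin{lemma}\label{lem:point}
For $v$ as in Proposition~\ref{prop:convex}, the set $K_v$ is a single point. Consequently $w$ is strictly convex, and $\xi_v:L\to\R^2$ is a homeomorphism.
\end{lemma}
\begin{proof}
Let $M=\max v$. The set $K_v=\{v=M\}$ is convex and has measure zero. Suppose that it is a nontrivial segment of the $x_1$-axis, centered at the origin.

Outside $K_v$, put $n=\nabla v/|\nabla v|$. The equation gives $n\cdot\nabla\PP=-|\nabla v|^p\diver n$, which is nonnegative because the level curves are convex. Following the gradient lines up to $K_v$, we obtain $\PP\le M^q/q$. Let $U$ be the decreasing one-dimensional profile defined by
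\[
\frac1{p'}|U'|^p+\frac1qU^q=\frac1qM^q,\qquad U(0)=M,
\]
so that $(|U'|^{p-1})'=U^{q-1}$. Write $v=U(r)$ with $r\ge0$. Outside $K_v$ we then have $0<|\nabla r|\le1$ and
\[
|U'(r)|^{p-1}\Delta_pr=v^{q-1}(1-|\nabla r|^p)\ge0 .
\]
Thus, in a small upper half-disc, $x_2-r$ is a nonnegative supersolution of the uniformly elliptic operator $\tr\big((I+(p-2)n\otimes n)D^2\,\cdot\,\big)$. It is not identically zero, since $\partial_{11}w>0$. By the strong maximum principle and Hopf's lemma, $r\le(1-\delta)x_2$ in a smaller half-disc, for some $\delta>0$. There $|\sigma|\le(1-\delta)M^{q-1}x_2$.

Integrate the equation over $(-a,a)\times(0,t)$, with $a>0$ small and fixed. As $t\downarrow0$ we get
\[
2at\,M^{q-1}(1-o(1))\le2at\,(1-\delta)M^{q-1}+O(t^2),
\]
a contradiction. So $K_v$ is a point. The last assertions follow from Proposition~\ref{prop:convex} and from the fact that $w\to\infty$ at $\partial L$.
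\end{proof}

\begin{lemma}\label{lem:body}
For $v$ as in Proposition~\ref{prop:convex}, the map $X_v$ is an embedding of $L$. The convex body $\mathcal C=\conv X_v(\overline L)$ has boundary $X_v(L)\cup(Z_v\times\{0\})$, and $N(\xi_v)$ is its outer normal along $X_v(L)$.
\end{lemma}
\begin{proof}
Fix $\eta\in\R^2$ and put $y_0=\xi_v^{-1}(\eta)$. We claim that $y_0$ is the only maximum point of $f=N(\eta)\cdot X_v$ on $\overline L$. This is clear for $\eta=0$.

For $\eta\ne0$, consider the curve $y(r)=\xi_v^{-1}(r\eta)$, $r\ge1$. It satisfies $\eta\cdot y'>0$ because $D\xi_v>0$. By \eqref{eq:height} and \eqref{eq:B}, $\nabla f(y(r))$ is a negative multiple of $\eta$ for $r>1$. So $f$ decreases strictly along the curve. As $r\to\infty$, the curve accumulates at points of $\partial L$ where $\eta$ is an outer normal. By Lemma~\ref{lem:Z}, these points maximize $f$ on $\partial L$. Hence $f(y_0)>\max_{\partial L}f$, and every maximum point is interior.

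At a maximum point, $N(\xi_v)$ is a multiple of $N(\eta)$. If the factor were negative, we would have $\xi_v\neq0$, since $N$ omits the direction $-e_3$. This is excluded by Lemma~\ref{lem:contact}(1). So $\xi_v=\eta$, and the claim follows.

In particular $X_v$ is injective on $L$. It is also a proper immersion into $\{\omega>0\}$, hence an embedding. Each supporting plane of $\mathcal C$ other than $\{\omega=0\}$ has normal $N(\eta)$ for some $\eta$, and it meets $\mathcal C$ only at $X_v(y_0)$. This gives the description of $\partial\mathcal C$.
\end{proof}

\section{A rigidity result}\label{sec:rigid}
We now compare $v$ with an arbitrary solution.

\begin{proposition}\label{prop:rigid}
Let $L$ be optimal for $Z$ and let $v$ be a ground state of $L$. Let $u$ solve \eqref{eq:LE} in a bounded convex open set $\Omega$, with $Z_u$ homothetic to $Z$. Then $u=\rho^\alpha v(\rho\,\cdot+c)$ and $\rho\Omega+c=L$, for some $\rho>0$ and $c\in\R^2$.
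\end{proposition}
\begin{proof}
By Proposition~\ref{prop:mink}, we may rescale $v$, choose the constants in $\zeta_u,\zeta_v$, and replace $Z$ by a homothetic copy, so that $Z_u=Z_v=Z$ and $0$ is an interior point of $Z$. Below, $\zeta,\omega,\xi,X,K$ refer to $u$.

\medskip\noindent\textbf{Step 1: the foliation.}
Let $\gamma(P)=\inf\{t>0:P\in t\,\mathcal C\}$ for $P$ in the upper half-space. By Lemma~\ref{lem:body}, the closure of $X_v(L)$ meets $\{\omega=0\}$ only along $\partial Z$. Thus $\mathcal C$ contains a half-ball centered at the origin, and $\gamma$ is continuous in $\{\omega\ge0\}$. In $\{\omega>0\}$ its level sets are the dilates of $X_v(L)$, which are the surfaces of rescalings of $v$. There $\gamma$ is $C^1$. It is analytic outside the ray through the highest point $(\zeta^*,\omega^*)$ of $\mathcal C$.

For $b\in\R^2$, define in $\Omega$
\[
X_b=X+(b,0),\qquad S_b=\gamma\circ X_b,\qquad\eta_b=\xi_v\circ X_v^{-1}(X_b/S_b).
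\]
The field $\eta_b$ is continuous, and $\nabla\gamma(X_b)$ is a positive multiple of $N(\eta_b)$. By \eqref{eq:height}, there is a positive function $a$ such that
\begin{equation}\label{eq:gradS}
\nabla S_b=a\big[k(\xi)(\eta_b-\xi)+B(\eta_b,\xi)\,\xi\big].
\end{equation}
Moreover $S_0\to1$ at $\partial\Omega$, by Lemma~\ref{lem:Z}. We shall prove that $\eta_0\equiv\xi$. In Steps 2--4, assume that this is false.

\medskip\noindent\textbf{Step 2: the zeros of $\eta_b-\xi$.}
Call a zero of $\eta_b-\xi$ \emph{regular} if it lies outside $K$, and \emph{singular} otherwise.

At a regular zero $x_0$, apply Lemma~\ref{lem:contact}(2) to $X_b$ and to the leaf through $X_b(x_0)$. The $\omega$-lines of the coordinates in that lemma are transversal to the leaf. So $S_b-S_b(x_0)$ is the product of $f-\tilde f$ and a nonvanishing analytic function. There are therefore two cases. Either $\eta_b=\xi$ near $x_0$, or $S_b$ has a saddle at $x_0$. In the second case $x_0$ is an isolated zero of $\eta_b-\xi$, with negative index. This follows from \eqref{eq:gradS}, since $B(\eta_b,\xi)=O(|\eta_b-\xi|^2)$ near $x_0$.

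By this dichotomy, the points where the first case occurs form an open and closed subset of the connected set $\Omega\setminus K$. Suppose that this subset is nonempty. Then $\eta_b\equiv\xi$ in $\Omega$, and $S_b$ is constant. The boundary values give $Z+b=tZ$ for some $t$, whence $t=1$ and $b=0$. This is contrary to our assumption. Thus, for every $b$, all regular zeros are saddles of $S_b$ and have negative index.

The singular zeros are the points $x\in K$ such that $H(x)=b$, where $H=(\omega/\omega^*)\zeta^*-\zeta$. On $K$ we have $DH=-(u^q/q)I$. Since $K$ is compact, each $b$ gives finitely many singular zeros. Since $|K|=0$ and $H$ is Lipschitz, almost every $b$ gives none. We call such $b$ \emph{generic}.

\medskip\noindent\textbf{Step 3: the inequality $S_0<1$.}
Let $x_0$ be a local maximum point of $S_b$. Near $x_0$ the map $X_b$ takes values in the convex set $S_b(x_0)\,\mathcal C$. So $N(\eta_b(x_0))\cdot X$ has a local maximum at $x_0$, and $N(\xi(x_0))$ is a multiple of $N(\eta_b(x_0))$. As in Lemma~\ref{lem:body}, a negative factor is excluded by Lemma~\ref{lem:contact}(1). Thus $x_0$ is a zero of $\eta_b-\xi$, and it is singular by Step~2. In particular, for generic $b$ the function $S_b$ has no local maximum.

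If $S_0\ge1$ somewhere in $\Omega$, then $S_0$ attains its maximum in $\Omega$, at finitely many points. Each of them is a strict local maximum. Hence $S_b$ has a local maximum for all small $b$, a contradiction. So $S_0<1$ in $\Omega$.

\medskip\noindent\textbf{Step 4: the index count.}
Since $0$ is interior to $Z$, Lemmas~\ref{lem:boundary} and~\ref{lem:Z} give $\xi\cdot\zeta>0$ near $\partial\Omega$. Likewise $\xi_v\cdot\zeta_v>0$ near $\partial L$. The height of $X/S_0$ tends to zero at $\partial\Omega$. Hence there is a collar $\mathcal U$ of $\partial\Omega$ in which
\begin{equation}\label{eq:collar}
\xi\cdot\zeta>0,\qquad\eta_0\cdot\zeta>0 .
\end{equation}
In particular $S_0$ is analytic in $\mathcal U$. By Step~3 and Sard's theorem, it has a regular value strictly between $\max_{\Omega\setminus\mathcal U}S_0$ and $1$. A component $\Gamma$ of the corresponding level set is a smooth Jordan curve in $\mathcal U$. The field $\nabla S_0$ is normal to $\Gamma$, so its winding number along $\Gamma$ is $1$.

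We claim that the fields
\[
k(\xi)(\eta_0-\xi)+rB(\eta_0,\xi)\,\xi,\qquad0\le r\le1,
\]
do not vanish on $\Gamma$. At a zero we would have $\eta_0=t\xi$ and $(1-t)k(\xi)=rB(t\xi,\xi)$, so that $t\le1$. By \eqref{eq:collar}, $t>0$. The range $0<t<1$ is excluded by \eqref{eq:B}, and $t=1$ would give $\nabla S_0=0$. This proves the claim.

By \eqref{eq:gradS}, the field $\eta_0-\xi$ has winding number $1$ along $\Gamma$. The same is true of $\eta_b-\xi$ for small generic $b$. But by Step~2 all the zeros of this field inside $\Gamma$ are isolated and have negative index. This contradiction proves that $\eta_0\equiv\xi$.

\medskip\noindent\textbf{Step 5: conclusion.}
By \eqref{eq:gradS}, $S_0\equiv1$. So $y=X_v^{-1}\circ X$ is a $C^1$ map from $\Omega$ to $L$, with $v\circ y=u$ and $\xi_v\circ y=\xi$. The second identity in \eqref{eq:dX}, applied to $u$ and to $v$, gives $dy=dx$. Thus $u=v(\cdot+c)$ in $\Omega$. Since $u$ vanishes on $\partial\Omega$, we have $\Omega+c=L$.
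\end{proof}

\section{Proof of the main results}\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
A ground state $v$ of $\Omega$ exists, by compactness of the Sobolev embedding. Let $u$ be any solution of \eqref{eq:LE}. By Proposition~\ref{prop:mink} there is an optimal set $L$ for $Z_u$. By Proposition~\ref{prop:rigid}, $\Omega$ is homothetic to $L$. Hence $\Omega$ itself is optimal for $Z_u$, that is,
\begin{equation}\label{eq:first}
\lambda_{p,q}(G)\,P_{Z_u}(G)^\theta\ge\lambda_{p,q}(\Omega)\,P_{Z_u}(\Omega)^\theta
\end{equation}
for every bounded convex open set $G$.

We may now apply Proposition~\ref{prop:rigid} with $L=\Omega$ and with the ground state $v$. It gives $u=\rho^\alpha v(\rho\,\cdot+c)$ and $\rho\Omega+c=\Omega$. Since $\Omega$ is bounded, $\rho=1$ and $c=0$, so $u=v$. The remaining assertions are Proposition~\ref{prop:convex} and Lemma~\ref{lem:point}.
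\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
Let $u$ be the solution in $\Omega=\Omega_0+\Omega_1$, and put $Z=Z_u$. By \eqref{eq:first},
\[
\lambda_{p,q}(\Omega_i)^{-1/\theta}\le\frac{P_Z(\Omega_i)}{P_Z(\Omega)}\,\lambda_{p,q}(\Omega)^{-1/\theta},\qquad i=0,1 .
\]
Since $P_Z(\Omega_0)+P_Z(\Omega_1)=P_Z(\Omega)$, adding these proves the inequality. If equality holds, both $\Omega_i$ are optimal for $Z$, and by Proposition~\ref{prop:rigid} both are homothetic to $\Omega$. The converse follows by scaling.
\end{proof}

\section{Further questions}\label{sec:further}
Our argument uses the dimension in the construction of $\zeta$, in the analysis of nodal domains and in the index count. It gives no information on convex sets of dimension at least three. There, as far as we know, uniqueness for all subcritical exponents is open even for $p=2$.

The surface $X$ can be defined whenever the Lagrangian has the form $u^qF(-u^{-q/p}\nabla u)$, with $F$ convex and $F(0)<0$. It is natural to ask whether Theorem~\ref{thm:main} holds in this class, and in particular for the anisotropic $p$-Laplacian. We have not checked the regularity theory that this would require. Adding a term $\lambda u^{p-1}$ to the equation destroys the invariance \eqref{eq:scaling}, and with it the foliation used in Section~\ref{sec:rigid}.

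\end{document}
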